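# Capacity of Gaussian Primitive Relay Channels With a Strong Direct Link or High-Rate Relay Links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gaussian primitive relay channel, in which a destination hears the source directly and is helped by $K\ge1$ relays through noiseless links of finite rate. Even for one relay, the capacity has been known only when decode-and-forward meets the cut-set bound. We find the capacity in two further regimes. In the first, the direct link is sufficiently stronger than the links to the relays, and the relay rates are arbitrary. In the second, the signal-to-noise ratios (SNRs) are arbitrary positive numbers, and the relay rates exceed an explicit finite threshold. In both, compress-and-forward with Gaussian codebooks and Gaussian test channels is optimal among all codes. The converse builds on the de Bruijn identity argument that Uğur, Estella Aguerri and Zaidi used for the Gaussian CEO problem under logarithmic loss. That argument needs a Gaussian source. We adapt it to arbitrary codebooks by applying it along a path of auxiliary Gaussian observations. As applications, we obtain the capacity of Cover's symmetric Gaussian relay channel for all SNRs of at least 0 dB and relay rates of at least 3 bits, and new capacity results for the receiver frequency-division relay channel.

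## I. Introduction

Consider a source whose signal is received in independent Gaussian noises by a destination and by $K$ relays. Each relay sends the destination a description of its observation over a noiseless link of finite rate. This is the Gaussian *primitive* relay channel [1], [2]. The relays neither interfere with the source nor combine coherently with it, so the only question is what they should describe. The capacity is nevertheless a long-standing open problem. For $K=1$ it is known when the relay hears the source so much better than the destination that decode-and-forward meets the cut-set bound [2], [3].

When the relays cannot decode, the natural scheme is compress-and-forward [3]. The relays then act as the agents of a Chief Executive Officer (CEO) problem under logarithmic loss, whose remote source is the transmitted codeword. For a memoryless Gaussian source, that problem was solved in [4]. A converse for the relay channel must allow any codebook, and relay mappings tailored to that codebook. In this paper we prove such a converse in two regimes.

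### A. Main Contributions

Let $\alpha$ be the SNR of the direct link and $\beta$ the sum of the SNRs at the relays. Write the Gaussian compress-and-forward rate as $\frac12\log(1+\Gamma)$. We show that this rate is the capacity if

$$
1+\alpha\ge\tfrac94(1+\beta)\qquad\text{or}\qquad 4(\alpha+\beta-\Gamma)(1+\Gamma)^2\le(\Gamma-\beta)^3 .
$$

The first condition does not involve the relay rates. The second holds for any positive SNRs once the relay rates are large enough. We do not determine the capacity for the remaining parameters, and for some of them compress-and-forward is suboptimal (Remark 2).

We start from the converse of [4], which adapts a technique of Ekrem and Ulukus [5]. There, each agent is summarized by a matrix $\boldsymbol\Omega$, defined by writing a minimum mean square error (MMSE) matrix as $\boldsymbol\Sigma-\boldsymbol\Sigma\boldsymbol\Omega\boldsymbol\Sigma$. Conditional independence removes the cross-terms of the MMSE matrix. The de Bruijn identity then gives the conditional Fisher information of the source, and hence a lower bound on its conditional differential entropy.

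The last step says nothing about a finite codebook. We instead define $\boldsymbol\Omega$ for a family of auxiliary Gaussian observations of the input and the relay signals. It is the gradient of a mutual information functional, it is monotone, and it is diagonal whenever the observation makes these signals conditionally independent. We integrate it along a path on which the terms that depend on the codebook alone cancel or have a favorable sign.

### B. Related Works

Cover [1] asked how large the relay rate must be for the capacity to equal its value with an unlimited link. For the symmetric Gaussian channel, Wu and Özgür [6] showed that the cut-set bound is loose, and Wu, Barnes and Özgür [7] showed that no finite rate suffices. Other upper bounds use reverse hypercontractivity [8] and optimal transport [9]. The closest earlier work is the strengthened cut-set bound of El Gamal, Gohari and Nair [10]. To our knowledge, none of these bounds meets the compress-and-forward rate at positive finite SNRs and relay rate. Compress-and-forward is known to be optimal for certain deterministic [11] and modulo-sum [12] channels.

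Sanderovich *et al.* [13] and Estella Aguerri *et al.* [14] prove its optimality for *oblivious* relays, which do not know the codebook. Their explicit Gaussian formulas also assume Gaussian inputs. We make neither assumption.

Two other ideas in our proof are borrowed. Creating conditional independence with an auxiliary Gaussian observation goes back to Ozarow [15] and Wagner *et al.* [16]. Comparing MMSE matrices through a linear update, as in Lemma 1, was used by Wang, Chen and Wu [17].

### C. Outline and Notation

Section II defines the model, Section III states the results, and Section IV applies them. The main proofs are in the appendices.

Logarithms are natural, and rates are in nats unless bits are indicated. We write $\mathcal K=\{1,\dots,K\}$, $\mathcal S^c=\mathcal K\setminus\mathcal S$ and $W_{\mathcal S}=(W_k)_{k\in\mathcal S}$. The positive semidefinite order is $\preceq$, and $|\mathbf D|$ is a determinant. A matrix acts on a tuple $V=(V_i)$ of vectors in $\mathbb R^n$ by $(\mathbf SV)_i=\sum_jS_{ij}V_j$. The matrix $\mathrm{mmse}(V|T)$ has entries $\frac1n\mathbb E\langle V_i-\mathbb E[V_i|T],\,V_j-\mathbb E[V_j|T]\rangle$.

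## II. Problem Formulation

For an input $X^n\in\mathbb R^n$, the destination and the relays observe

$$
Y^n=\sqrt\alpha\,X^n+N_0^n,\qquad Z_k^n=\sqrt{\beta_k}\,X^n+N_k^n,\quad k\in\mathcal K. \tag{1}
$$

The noise samples are independent standard Gaussian variables, independent of $X^n$. We assume $\alpha>0$ and $\beta_k>0$, and put $\beta=\sum_k\beta_k$. The link from relay $k$ has rate $C_k\in[0,\infty)$.

**Definition 1.** A code of blocklength $n$ and rate $R$ consists of:

- an encoder mapping a message, uniform over $\lceil e^{nR}\rceil$ values, to $X^n$ with $\mathbb E\|X^n\|^2\le n$;
- for each $k$, a mapping from $Z_k^n$ to an index $W_k$ taking at most $e^{nC_k}$ values;
- a decoder estimating the message from $(Y^n,W_{\mathcal K})$. ∎

**Definition 2.** The capacity $C^\star$ is the supremum of the rates for which there are codes whose average error probability tends to zero as $n\to\infty$. ∎

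## III. Main Results

We first state the capacity result, and then the inequality behind its converse.

### A. Capacity

For $\mathbf r\in[0,\infty)^K$ and $\mathcal S\subseteq\mathcal K$, let

$$
R_{\mathcal S}(\mathbf r)=\frac12\log\Big(1+\alpha+\sum_{k\in\mathcal S^c}\beta_k(1-e^{-2r_k})\Big)+\sum_{k\in\mathcal S}(C_k-r_k).
$$

Define $R_{\rm CF}$ and $\Gamma$ by

$$
R_{\rm CF}=\max_{\mathbf r}\min_{\mathcal S\subseteq\mathcal K}R_{\mathcal S}(\mathbf r)=\tfrac12\log(1+\Gamma). \tag{2}
$$

The maximum is attained because $R_{\mathcal K}(\mathbf r)\to-\infty$ as $\|\mathbf r\|\to\infty$.

**Theorem 1.** *The capacity is $C^\star=R_{\rm CF}$ if*

$$
1+\alpha\ge\tfrac94(1+\beta), \tag{3}
$$

*or if*

$$
4(\alpha+\beta-\Gamma)(1+\Gamma)^2\le(\Gamma-\beta)^3. \tag{4}
$$

*Proof.* The direct part is known. For any admissible input law and test channels $p(u_k|z_k)$, compress-and-forward with joint decoding [13], [18] achieves every rate below

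$$
\min_{\mathcal S}\Big[I(X;Y,U_{\mathcal S^c})+\sum_{k\in\mathcal S}\big(C_k-I(Z_k;U_k|X)\big)\Big].
$$

Take $X\sim\mathcal N(0,1)$. Let $U_k$ be $Z_k$ plus independent Gaussian noise of variance $1/(e^{2r_k}-1)$, or a constant if $r_k=0$. This gives (2). The converse is in Appendix A. ∎

For one relay, the result has a closed form.

**Corollary 1.** *Let $K=1$ and $\tau=\beta e^{-2C_1}/(1+\alpha)$. If (3) holds, or if*

$$
4\tau(1+\alpha+\beta)^3\le\big(\alpha-(1+\beta)\tau\big)^3, \tag{5}
$$

*then*

$$
C^\star=\tfrac12\log(1+\alpha+\beta)-\tfrac12\log(1+\tau). \tag{6}
$$

*Proof.* The function $R_\emptyset$ increases and $R_{\{1\}}$ decreases. They meet at $e^{-2r_1}=(1+\alpha+\beta)/((1+\alpha)e^{2C_1}+\beta)$. Hence $1+\Gamma=(1+\alpha+\beta)/(1+\tau)$, and (4) becomes (5). ∎

**Remark 1.** Condition (4) holds whenever

$$
\sum_k\beta_k(1+\beta_k)e^{-2C_k}\le\frac{\alpha^3}{32(1+\alpha+\beta)^2}. \tag{7}
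$$

Indeed, the choice $e^{-2r_k}=\min\{1,(1+\beta_k)e^{-2C_k}\}$ gives $R_{\mathcal S}\ge R_\emptyset$ for all $\mathcal S$. Thus $\alpha+\beta-\Gamma$ is at most the left side of (7). Then $\Gamma-\beta\ge\alpha/2$, and (4) follows. Theorem 1 therefore covers every channel (1) at all sufficiently large finite relay rates. ∎

**Remark 2.** Some condition is necessary. If $K=1$, $C_1>0$ and $\Gamma<\beta$, the decode-and-forward rate $\min\{\frac12\log(1+\beta),\frac12\log(1+\alpha)+C_1\}$ exceeds $R_{\rm CF}$. Condition (4) requires $\Gamma$ to exceed $\beta$ by a margin. We do not claim that the thresholds (3) and (4) are sharp. The proof also needs the direct link, so it does not cover $\alpha=0$. ∎

### B. An Extremal Inequality for Arbitrary Inputs

Fix $\gamma_1,\dots,\gamma_K\in(0,1]$ and put

$$
\nu=1+\alpha+\sum_k\beta_k(1-\gamma_k),\qquad \theta_k=\frac{\beta_k\gamma_k}{\nu},\qquad \theta=\sum_k\theta_k,\qquad \lambda=\frac{1+\beta}{\nu}. \tag{8}
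$$

Note that $\lambda-\theta=1-\alpha/\nu>0$.

**Theorem 2.** *Let $X^n$ have any law with $\mathbb E\|X^n\|^2\le n$. Let the $W_k$ be produced from the respective $Z_k^n$ by independent channels that have densities with respect to $\sigma$-finite measures. Assume $I(Z_k^n;W_k)<\infty$, and put $r_k=\frac1nI(Z_k^n;W_k|X^n)$. If (3) holds, or if $4\theta\le(1-\lambda)^3$, then*

$$
\frac1nI(X^n;Y^n,W_{\mathcal K})\le\frac12\log\nu+\sum_k\theta_k\Big(r_k-\frac12\log\frac1{\gamma_k}\Big). \tag{9}
$$

*Proof.* See Appendix B. ∎

**Remark 3.** The right side of (9) is the tangent plane of the concave function $R_\emptyset$ at $r_k=\frac12\log(1/\gamma_k)$. For a memoryless Gaussian input, the converse of [4] bounds the left side by $R_\emptyset(\mathbf r)$. Theorem 2 shows that the indicated tangent planes remain valid for every input. ∎

## IV. Applications

### A. Cover's Symmetric Relay Channel

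The Gaussian form of the problem in [1] has $K=1$ and $\alpha=\beta$. The gap between $C^\star$ and $\frac12\log(1+2\alpha)$ was shown to be positive in [7]. We can now give its value.

**Corollary 2.** *If $\alpha=\beta\ge1$ and $C_1$ is at least 3 bits, then*

$$
C^\star=\frac12\log(1+2\alpha)-\frac12\log\Big(1+\frac{\alpha}{1+\alpha}e^{-2C_1}\Big).
$$

*For $0<\alpha=\beta<1$, the same formula holds for all sufficiently large $C_1$.*

*Proof.* Condition (5) reads

$$
4e^{-2C_1}\,\frac{(2+1/\alpha)^3}{1+1/\alpha}\le(1-e^{-2C_1})^3 .
$$

This holds for large $C_1$. For $\alpha\ge1$ the fraction is at most $27/2$, and $54/64<(63/64)^3$. ∎

### B. Receiver Frequency-Division Relay Channel

In this model [19], a single causal relay with unit power reaches the destination through an orthogonal Gaussian channel of SNR $\rho$.

**Corollary 3.** *Let $\tau=\beta/((1+\alpha)(1+\rho))$. If (3) or (5) holds, the capacity is given by (6).*

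*Proof.* Put $C_1=\frac12\log(1+\rho)$. A channel code turns the orthogonal channel into a reliable link of any rate below $C_1$, used with a delay of one block. For the converse, let $W_1$ be the output sequence of that channel. It has a density given $Z_1^n$, and $I(Z_1^n;W_1)\le nC_1$. Appendix A then applies unchanged. ∎

**Example 1.** Let $\alpha=8$ and $\beta=3$. Condition (3) holds, so the capacity is determined for every $\rho$. For $\rho=1$ it is $\frac12\log_2(72/7)\approx1.681$ bits. Direct transmission gives $1.585$ bits, and the cut-set bound is $1.792$ bits. ∎

## Appendix A: Proof of the Converse of Theorem 1

Consider a reliable sequence of codes of rate $R$, and put $r_k=\frac1nI(Z_k^n;W_k|X^n)$. For every $\mathcal S$,

$$
\begin{aligned}
n(R-o(1))&\overset{(a)}\le I(X^n;Y^n,W_{\mathcal K})\\
&\overset{(b)}\le I(X^n;Y^n,W_{\mathcal S^c})+\sum_{k\in\mathcal S}I(X^n;W_k)\\
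&\overset{(c)}\le I(X^n;Y^n,W_{\mathcal S^c})+n\sum_{k\in\mathcal S}(C_k-r_k).
\end{aligned}\tag{10}
$$

Here (a) is Fano's inequality, (b) uses the independence of $Y^n,W_1,\dots,W_K$ given $X^n$, and (c) uses $I(X^n;W_k)=I(Z_k^n;W_k)-nr_k$.

Let $\mathbf r^*$ attain (2), and set $\gamma_k=e^{-2r_k^*}$. We check that Theorem 2 applies to every nonempty set $\mathcal T$ of relays. Condition (3) clearly passes to subsets.

Suppose instead that (4) holds. Let $\Delta=\sum_k\beta_k\gamma_k$ and $\Delta^*=\alpha+\beta-\Gamma$. Since $R_{\rm CF}\le R_\emptyset(\mathbf r^*)$, we have $0<\Delta\le\Delta^*$, and (4) forces $\Delta^*<\alpha$. The function

$$
d\mapsto \frac{4d(1+\alpha+\beta-d)^2}{(\alpha-d)^3}
$$

increases on $(0,\alpha)$ and is at most 1 at $\Delta^*$. Hence $4\Delta\nu^2\le(\alpha-\Delta)^3$. Restricting the sums to $\mathcal T$ decreases both $\Delta$ and $\nu$, so the inequality persists. Since $\theta=\Delta/\nu$ and $1-\lambda=(\alpha-\Delta)/\nu$, it is exactly the condition $4\theta\le(1-\lambda)^3$ for $\mathcal T$.

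Let $L_{\mathcal S}$ be the tangent plane of $R_{\mathcal S}$ at $\mathbf r^*$. Apply Theorem 2 in (10) with $\mathcal T=\mathcal S^c$. For $\mathcal S=\mathcal K$, use $I(X^n;Y^n)\le\frac n2\log(1+\alpha)$. This gives

$$
R-o(1)\le\min_{\mathcal S}L_{\mathcal S}(\mathbf r).
$$

If this minimum exceeded $R_{\rm CF}$, every $R_{\mathcal S}$ that equals $R_{\rm CF}$ at $\mathbf r^*$ would have a positive derivative in the direction $\mathbf r-\mathbf r^*$. A small step in that direction would increase $\min_{\mathcal S}R_{\mathcal S}$, contradicting the choice of $\mathbf r^*$. Thus $R\le R_{\rm CF}$. ∎

## Appendix B: Proof of Theorem 2

We drop the superscript $n$. The proof uses three lemmas, which are proved in Appendices C–E.

Let $V$ be a tuple of random vectors in $\mathbb R^n$ with finite second moments, let $T$ be a random variable, and let $\mathbf J\succ\mathbf 0$. For $\mathbf D$ in the convex set $\mathcal D=\{\mathbf 0\prec\mathbf D\preceq\mathbf J^{-1}\}$, define

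$$
O_{\mathbf D}=\mathbf SV+\mathbf S^{1/2}G,\qquad \mathbf S=\mathbf D^{-1}-\mathbf J,
$$

where $G$ is standard Gaussian and independent of everything else. Following [4], define $\boldsymbol\Omega(\mathbf D)$ by

$$
\mathrm{mmse}(V|O_{\mathbf D},T)=\mathbf D-\mathbf D\,\boldsymbol\Omega(\mathbf D)\,\mathbf D. \tag{11}
$$

**Lemma 1.** *The function $\frac2nI(V;O_{\mathbf D}|T)+\log|\mathbf D|$ is continuous on $\mathcal D$. In the interior it is continuously differentiable, with gradient $\boldsymbol\Omega(\mathbf D)$. Moreover, $\mathbf D'\preceq\mathbf D$ implies $\boldsymbol\Omega(\mathbf D)\preceq\boldsymbol\Omega(\mathbf D')$.*

Put $V_0=\sqrt\nu X$ and $V_k=Z_k/\sqrt{\gamma_k}$. We use this construction in three ways.

*The input alone.* Take $V=V_0$, $T$ constant and $\mathbf J=1/\nu$. For $0<x\le\nu$, let

$$
\Psi_0(x)=\tfrac2nI(V_0;O_x)+\log(x/\nu),
$$

and write $\omega_0(x)$ for the scalar defined by (11). Linear estimation gives $\mathrm{mmse}(V_0|O_x)\le x$. Thus $\omega_0=\Psi_0'$ is nonnegative and nonincreasing, and $\Psi_0\le\Psi_0(\nu)=0$.

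*One relay.* Take $V=V_k$, $T=(X,W_k)$ and $\mathbf J=1$. For $0<u\le1$, let

$$
\Psi_k(u)=\tfrac2nI(V_k;O_u,W_k|X)+\log(\gamma_ku),
$$

and write $\omega_k(u)$ for the scalar defined by (11). Then $\Psi_k$ is concave with derivative $\omega_k$, and $\Psi_k(1)=2r_k+\log\gamma_k$. The chain rule gives

$$
\Psi_k(u)=\log\big(1-(1-\gamma_k)u\big)+\tfrac2nI(V_k;W_k|X,O_u).
$$

The last term lies in $[0,2r_k]$, so $\Psi_k(0+)$ is finite and nonnegative. Put $\psi_k=\Psi_k-\Psi_k(0+)$.

*The whole network.* Take $V=(V_0,\dots,V_K)$, $T=W_{\mathcal K}$ and

$$
\mathbf J=\begin{bmatrix}\lambda&-\mathbf s^{\mathsf T}\\-\mathbf s&\mathbf I\end{bmatrix},\qquad \mathbf s=(\sqrt{\theta_1},\dots,\sqrt{\theta_K})^{\mathsf T}.
$$

This matrix is positive definite because $\lambda>\theta$. From now on, $\mathcal D$ and $\boldsymbol\Omega$ refer to this case. We write $\boldsymbol\Omega_{\mathcal K}$ for the lower right $K\times K$ block of $\boldsymbol\Omega$. By Lemma 1, $\boldsymbol\Omega$ is the gradient of

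$$
F(\mathbf D)=\tfrac2nI(V;O_{\mathbf D},W_{\mathcal K})+\log|\mathbf D|-\log\nu+\sum_k\log\gamma_k .
$$

We evaluate $F$ on the matrices

$$
\mathbf D(x,u,t)=\begin{bmatrix}x&t\mathbf s^{\mathsf T}\\ t\mathbf s&u\mathbf I+\frac{t^2}{x}\mathbf s\mathbf s^{\mathsf T}\end{bmatrix},\qquad
\mathbf D(x,u,t)^{-1}=\begin{bmatrix}\frac1x+\frac{t^2\theta}{x^2u}&-\frac{t}{xu}\mathbf s^{\mathsf T}\\ -\frac{t}{xu}\mathbf s&\frac1u\mathbf I\end{bmatrix}, \tag{12}
$$

with $x,u>0$. By a Schur complement of $\mathbf D^{-1}-\mathbf J$, such a matrix is interior to $\mathcal D$ if

$$
u<1\qquad\text{and}\qquad\big(\tfrac1x-\lambda+\theta\big)(1-u)>\theta\big(1-\tfrac tx\big)^2. \tag{13}
$$

**Lemma 2.** *(i) If $\mathbf D=\mathrm{diag}(x,u_1,\dots,u_K)\in\mathcal D$, then*

$$
F(\mathbf D)=\Psi_0(x)+\sum_k\Psi_k(u_k),\qquad \boldsymbol\Omega(\mathbf D)=\mathrm{diag}\big(\omega_0(x),\omega_1(u_1),\dots,\omega_K(u_K)\big).
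$$

*(ii) If $\mathbf D=\mathbf D(x,u,t)\in\mathcal D$ and $u<1$, then $\boldsymbol\Omega_{\mathcal K}(\mathbf D)\preceq\mathrm{diag}(\omega_1(u),\dots,\omega_K(u))$.*

*(iii) If $\mathbf D=\mathbf D(x,u,t)\in\mathcal D$, then $\Omega_{00}(\mathbf D)\ge\omega_0(\ell)\ge0$, where $\ell\in(0,\nu]$ is given by*

$$
\frac1\ell=\frac1x-\frac{t^2c(u)}{x^2},\qquad c(u)=\sum_k\frac{\theta_k(1-\gamma_k)}{1-(1-\gamma_k)u}. \tag{14}
$$

The hypotheses of Theorem 2 enter only through the next lemma.

**Lemma 3.** *Under either hypothesis, $\lambda<1$. Let $a=\lambda(2-\lambda)$. There is $\varepsilon\in(0,1/\lambda)$ such that, with $b=a+\lambda\theta-\theta/\varepsilon$,*

$$
\frac1{1/\lambda-\varepsilon}\le\max\Big\{\frac{1+\alpha}\nu,\ a-\frac{a^2\theta}{1-a}\Big\}, \tag{15}
$$

$$
0<b\le a,\qquad \frac{\theta}{\varepsilon b}+\frac ba\le1+\theta. \tag{16}
$$

At $\mathbf D(1,1,1)$ the determinant is 1 and $\mathbf S=\mathrm{diag}(\alpha/\nu,0,\dots,0)$. The observation is then equivalent to $Y$, so

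$$
F(\mathbf D(1,1,1))=\tfrac2nI(X;Y,W_{\mathcal K})-\log\nu+\sum_k\Psi_k(1).
$$

Inequality (9) is therefore equivalent to

$$
F(\mathbf D(1,1,1))\le\sum_k(1+\theta_k)\Psi_k(1). \tag{17}
$$

We prove (17) by moving to a diagonal matrix along two paths. The first produces a negative term that depends on the codebook. It cancels a positive term that arises on the second.

**Step 1: The first path.** Follow $\mathbf D(1/z,u(z),1)$ for $\lambda\le z\le1$, where $u(z)=\max\{z,a\}$. Note that $\lambda<a<1$ and $1-a=(1-\lambda)^2$. For $\lambda<z<1$ we have $z-\lambda+\theta>\theta$ and $1-u(z)\ge(1-z)^2$, so (13) holds. By Lemma 2(ii) and (iii), for $z\ne a$,

$$
\frac{dF}{dz}=-\frac{\Omega_{00}}{z^2}+\mathrm{tr}\big(\boldsymbol\Omega_{\mathcal K}(u'\mathbf I+\mathbf s\mathbf s^{\mathsf T})\big)
\le-\frac{\omega_0(\ell)}{z^2}+\sum_k(u'+\theta_k)\,\omega_k(u). \tag{18}
$$

View $\ell$ as a function of $x=1/z\in[1,1/\lambda]$. As $x$ increases, $c=c(u)$ does not increase. Hence $\ell-x=c/(1-c/x)$ is nonnegative and nonincreasing. From (14) and $c(a)\le\theta/(1-a)$,

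$$
\frac1{\ell(1)}=\frac{1+\alpha}{\nu},\qquad \frac1{\ell(1/a)}\ge a-\frac{a^2\theta}{1-a}.
$$

By (15), some $x_*\in\{1,1/a\}$ satisfies $x_*\le\ell(x_*)\le1/\lambda-\varepsilon$. The interval $[x_*,x_*+\varepsilon]$ lies in $[1,1/\lambda]$, and on it $\ell(x)\le1/\lambda-\varepsilon+x-x_*$. Since $\omega_0$ is nonnegative and nonincreasing,

$$
\int_1^{1/\lambda}\omega_0(\ell(x))\,dx\ \ge\ \int_{1/\lambda-\varepsilon}^{1/\lambda}\omega_0(x)\,dx=:Q.
$$

Integrating (18) gives

$$
F(\mathbf D(1,1,1))\le F(\mathbf D(1/\lambda,a,1))-Q+\sum_k\Big[(1+\theta_k)\big(\psi_k(1)-\psi_k(a)\big)+\theta_k(a-\lambda)\omega_k(a)\Big]. \tag{19}
$$

**Step 2: The second path.** For $0<t\le1$, let

$$
u_t=ta+t(1-t)\lambda\theta,\qquad \mathbf D_t=\mathbf D(1/\lambda,u_t,t).
$$

Condition (13) holds for $0<t<1$ because $1-u_t-(1-t\lambda)^2=t(1-t)\lambda(\lambda-\theta)>0$. Denoting derivatives in $t$ by a dot, write

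$$
\dot{\mathbf D}_t=\mathbf M+\begin{bmatrix}-\varepsilon&\mathbf 0\\ \mathbf 0&\mathbf R_t\end{bmatrix},\qquad
\mathbf M=\begin{bmatrix}\varepsilon&\mathbf s^{\mathsf T}\\ \mathbf s&\mathbf s\mathbf s^{\mathsf T}/\varepsilon\end{bmatrix},\qquad
\mathbf R_t=\dot u_t\mathbf I+\big(2t\lambda-\tfrac1\varepsilon\big)\mathbf s\mathbf s^{\mathsf T}.
$$

Clearly $\mathbf M\succeq\mathbf 0$. Also $\mathbf R_t\succ\mathbf 0$: its eigenvalue along $\mathbf s$ is $b$, and its other eigenvalues equal $\dot u_t\ge\lambda(2-\lambda-\theta)>0$. With $\mu_k=\theta_k/\theta$, its $k$th diagonal entry is $\mu_kb+(1-\mu_k)\dot u_t$.

The matrix $\mathbf D_t-t\mathbf M$ is block diagonal. Its lower block has eigenvalue $tb$ along $\mathbf s$, and its other eigenvalues equal $u_t\ge ta\ge tb$. Hence

$$
\mathbf D_t\succeq\mathbf D_t':=\mathrm{diag}(1/\lambda-t\varepsilon,\,tb,\dots,tb)\succ\mathbf 0.
$$

It follows that

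$$
\begin{aligned}
\frac{d}{dt}F(\mathbf D_t)&=\mathrm{tr}(\boldsymbol\Omega\mathbf M)-\varepsilon\Omega_{00}+\mathrm{tr}(\boldsymbol\Omega_{\mathcal K}\mathbf R_t)\\
&\overset{(a)}\le\varepsilon\omega_0(1/\lambda-t\varepsilon)+\sum_k\Big[\frac{\theta_k}\varepsilon\omega_k(tb)+\big(\mu_kb+(1-\mu_k)\dot u_t\big)\omega_k(u_t)\Big]\\
&\overset{(b)}\le\varepsilon\omega_0(1/\lambda-t\varepsilon)+\sum_k\Big[\frac{\theta_k}\varepsilon\omega_k(tb)+\mu_kb\,\omega_k(ta)+(1-\mu_k)\dot u_t\,\omega_k(u_t)\Big].
\end{aligned}\tag{20}
$$

Here (a) uses $\boldsymbol\Omega(\mathbf D_t)\preceq\boldsymbol\Omega(\mathbf D_t')$ and the three parts of Lemma 2, and (b) uses $u_t\ge ta$.

To handle the end of the path, integrate along the segment from $\mathbf D_t'$ to $\mathbf D_t$. Lemma 1 gives

$$
F(\mathbf D_t)\le F(\mathbf D_t')+\mathrm{tr}\big(\boldsymbol\Omega(\mathbf D_t')(\mathbf D_t-\mathbf D_t')\big).
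$$

The diagonal entries of $\mathbf D_t-\mathbf D_t'$ are nonnegative and $O(t)$. The values $\omega_0(1/\lambda-t\varepsilon)$ are bounded, and concavity gives $t\,\omega_k(tb)\le\psi_k(tb)/b\to0$. By Lemma 2(i) and $\Psi_0\le0$,

$$
\limsup_{t\to0}F(\mathbf D_t)\le\sum_k\Psi_k(0+).
$$

Integrating (20) now yields

$$
F(\mathbf D(1/\lambda,a,1))\le Q+\sum_k\Big[\Psi_k(0+)+\mu_k\Big(\frac{\theta}{\varepsilon b}\psi_k(b)+\frac ba\psi_k(a)\Big)+(1-\mu_k)\psi_k(a)\Big]. \tag{21}
$$

**Step 3: Combining the bounds.** Let $h_k=\psi_k(a)-a\,\omega_k(a)$. Concavity and $\psi_k(0+)=0$ give $h_k\ge0$ and $\psi_k(b)\le h_k+b\,\omega_k(a)$. Therefore

$$
\begin{aligned}
\frac{\theta}{\varepsilon b}\psi_k(b)+\frac ba\psi_k(a)+\theta(a-\lambda)\omega_k(a)
&\le\Big(\frac\theta{\varepsilon b}+\frac ba\Big)h_k+\Big(\frac\theta\varepsilon+b+\theta(a-\lambda)\Big)\omega_k(a)\\
&\overset{(a)}\le(1+\theta)\psi_k(a),
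\end{aligned}\tag{22}
$$

where (a) uses (16) and $\theta/\varepsilon+b=a+\lambda\theta$.

Substitute (21) in (19), so that $Q$ cancels. By (22) and $\theta_k=\mu_k\theta$, the terms involving $\psi_k(a)$, $\psi_k(b)$ and $\omega_k(a)$ have a nonpositive sum. Thus

$$
F(\mathbf D(1,1,1))\le\sum_k\big[\Psi_k(0+)+(1+\theta_k)\psi_k(1)\big]=\sum_k\big[(1+\theta_k)\Psi_k(1)-\theta_k\Psi_k(0+)\big].
$$

Since $\Psi_k(0+)\ge0$, this proves (17). ∎

## Appendix C: Proof of Lemma 1

We use the MMSE form of the de Bruijn identity [20], [21]. For $V$ with finite second moments, the function $\mathbf S\mapsto I(V;\mathbf SV+\mathbf S^{1/2}G)$ is concave and nondecreasing on $\mathbf S\succeq\mathbf 0$. At $\mathbf S\succ\mathbf 0$, its gradient is $n/2$ times the MMSE matrix.

The same holds given $T$, by averaging, since the conditional gradient is dominated by the conditional second moments. A differentiable concave function is continuously differentiable. Replacing $\mathbf S$ by $\mathbf S+\delta\mathbf I$ adds at most $\frac\delta2\mathbb E\|V\|^2$ to the mutual information, which gives continuity up to the boundary. The gradient formula follows from $d\mathbf S=-\mathbf D^{-1}(d\mathbf D)\mathbf D^{-1}$ and (11).

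For monotonicity, let $\boldsymbol\Theta=\mathbf D'^{-1}-\mathbf D^{-1}\succeq\mathbf 0$, and let $O'=\boldsymbol\Theta V+\boldsymbol\Theta^{1/2}G'$ with fresh noise $G'$. The sum $O_{\mathbf D}+O'$ is a version of $O_{\mathbf D'}$ and is a sufficient statistic of $(O_{\mathbf D},O')$. Put $\hat V=\mathbb E[V|O_{\mathbf D},T]$. The estimate $\hat V+\mathbf D'(O'-\boldsymbol\Theta\hat V)$ has error

$$
\mathbf D'\big(\mathbf D^{-1}(V-\hat V)-\boldsymbol\Theta^{1/2}G'\big).
$$

Hence

$$
\mathbf D'^{-1}\,\mathrm{mmse}(V|O_{\mathbf D'},T)\,\mathbf D'^{-1}\preceq\mathbf D^{-1}\,\mathrm{mmse}(V|O_{\mathbf D},T)\,\mathbf D^{-1}+\boldsymbol\Theta .
$$

By (11), this is $\boldsymbol\Omega(\mathbf D)\preceq\boldsymbol\Omega(\mathbf D')$. ∎

## Appendix D: Proof of Lemma 2

Let $p_k(w_k|z_k)$ be the density of the channel of relay $k$. By (1), (8) and Bayes' rule, the law of $V$ given $(O_{\mathbf D},W_{\mathcal K})=(o,w)$ is proportional to

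$$
e^{\langle o,v\rangle-\frac12\langle v,\mathbf D^{-1}v\rangle}\;e^{\|v_0\|^2/(2\nu)}P_{V_0}(dv_0)\prod_kp_k(w_k|\sqrt{\gamma_k}\,v_k)\,e^{(1-\gamma_k)\|v_k\|^2/2}\,dv_k. \tag{23}
$$

*(i)* For diagonal $\mathbf D$, (23) is a product measure, so the cross-terms of the MMSE matrix vanish.

The factor for $V_0$ depends only on $o_0$. Since $\sqrt{\theta_k}V_k=(\beta_k/\nu)V_0+\sqrt{\beta_k/\nu}\,N_k$, component 0 of $O_{\mathbf D}$ equals $(1/x-1/\nu)V_0$ plus independent Gaussian noise of variance $1/x-1/\nu$. This is the observation that defines $\Psi_0(x)$.

The factor for $V_k$ depends only on $(o_k,w_k)$. Component $k$ of $O_{\mathbf D}$ equals $\sqrt{\theta_k}V_0+(1/u_k-1)V_k$ plus independent Gaussian noise of variance $1/u_k-1$. Given $X$, this is equivalent to the observation $O_{u_k}$ that defines $\Psi_k(u_k)$. Thus the law of $V_k$ given $(O_{\mathbf D},W_{\mathcal K})$, with or without $V_0,\dots,V_{k-1}$, is its law given $(X,O_{u_k},W_k)$.

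These facts give the diagonal entries of $\boldsymbol\Omega$. They also give the formula for $F$, by the chain rule and the independence of $V_1,\dots,V_K$ given $X$.

*(ii)* For $0<u'<u$ and sufficiently small $x'>0$, we have $\mathrm{diag}(x',u',\dots,u')\preceq\mathbf D(x,u,t)$. Apply Lemma 1 and part (i), take the lower right block, and let $u'\uparrow u$.

*(iii)* Let $j_0$ be the upper left entry of $\mathbf D^{-1}$ in (12), and let $j_k=-t\sqrt{\theta_k}/(xu)$ be the other entries of its first row. Put $m_k=1/u-1+\gamma_k>0$. Direct calculation shows that

$$
j_0-\sum_k\frac{j_k^2}{m_k}=\frac1x-\frac{t^2c(u)}{x^2}=\frac1\ell .
$$

The law of $V$ given $O_{\mathbf D}$ alone is (23) without the factors $p_k$. Given also $V_0=v_0$, the $V_k$ are independent Gaussian vectors with means $(o_k-j_kv_0)/m_k$ and variances $1/m_k$ per coordinate. Integrating them out shows that the linear Gaussian channel from $V_0$ to $O_{\mathbf D}$ has SNR $1/\ell-1/\nu$. Hence $\ell\in(0,\nu]$ and $\mathrm{mmse}(V_0|O_{\mathbf D})=\ell-\ell^2\omega_0(\ell)$. Therefore

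$$
\begin{aligned}
\Omega_{00}(\mathbf D)&=j_0-\mathrm{mmse}\Big(j_0V_0+\sum_kj_kV_k\,\Big|\,O_{\mathbf D},W_{\mathcal K}\Big)\\
&\overset{(a)}\ge j_0-\sum_k\frac{j_k^2}{m_k}-\frac1{\ell^2}\,\mathrm{mmse}(V_0|O_{\mathbf D})=\omega_0(\ell),
\end{aligned}
$$

where (a) drops $W_{\mathcal K}$ from the conditioning and applies the law of total variance given $V_0$. ∎

## Appendix E: Proof of Lemma 3

Put $q=2-\lambda+\theta$ and $\varepsilon=\eta/\lambda$. In each case we choose $\eta\in(0,1)$ so that (15) holds and

$$
\theta(1-\lambda\eta)\le(1-\lambda)\,q\,\eta^2. \tag{24}
$$

*Case 1: (3) holds.* Then $\theta<\lambda\le4/9$. Take $\eta=5/9$. The left side of (15) is $9\lambda/4\le(1+\alpha)/\nu$. Since $\theta/q\le\lambda/2$,

$$
\frac{\theta(1-\lambda\eta)}q\le\frac{\lambda(1-\lambda\eta)}2\le\frac{122}{729}<\frac{125}{729}\le(1-\lambda)\eta^2 .
$$

*Case 2: $4\theta\le\delta^3$, where $\delta=1-\lambda$.* Then $0<\delta<1$. Take $\eta=2\delta/(3+2\delta)$. Using $a=1-\delta^2$ and $(1+\delta)^2(1-\delta)\le32/27$,

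$$
\frac1\lambda\Big(a-\frac{a^2\theta}{1-a}\Big)\ge1+\delta-\frac{\delta(1+\delta)^2(1-\delta)}4\ge1+\frac{2\delta}3=\frac1{1-\eta}.
$$

This gives (15). Also,

$$
(1-\lambda)q\eta^2\ge\frac{4\delta^3(1+\delta)}{(3+2\delta)^2}\ge\frac{\delta^3}4\ge\theta,
$$

which gives (24).

It remains to deduce (16). Inequality (24) rearranges to

$$
\eta(2-\lambda)\le(\eta q-\theta)\big(1+\eta(1-\lambda)\big).
$$

Since $\varepsilon b=\eta q-\theta$, it follows that $b>0$ and

$$
\frac{\theta}{\varepsilon b}\le\theta\,\frac{1+\eta(1-\lambda)}{\eta(2-\lambda)}.
$$

By the definition of $b$,

$$
\frac ba=1-\theta\,\frac{1-\eta}{\eta(2-\lambda)}\le1.
$$

Adding these two expressions gives $\theta/(\varepsilon b)+b/a\le1+\theta$. ∎
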